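\documentclass[12pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{op}[theorem]{Open Problem}
\renewcommand{\labelenumi}{\textup{(\alph{enumi})}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathrm D}
\newcommand{\E}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\di}{div}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Endpoint multilinear restriction]{Endpoint multilinear restriction for spheres and paraboloids via Hessian equations}
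\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the endpoint multilinear restriction conjecture of Bennett, Carbery and Tao for the sphere and for paraboloids of any signature, in all dimensions. The result follows from global $L^{2/(n-1)}$ bounds for Jacobians of solutions of the Helmholtz equation and for Wronskians of solutions of the Schr\"odinger equation. We obtain these bounds by the nonlinear duality method of Serre and of Guerra--Rai\c t\u a--Schrecker, testing the stress tensor of the waves against the solution of a Hessian equation. Dispersion produces a fourth order error term. The main point is that this term can be controlled when the right-hand side of the Hessian equation is the density of the waves themselves.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Multilinear restriction estimates}

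Waves which travel in independent directions can overlap only to a limited extent. Multilinear restriction estimates quantify this fact, and they underlie the Bourgain--Guth approach to the restriction problem \cite{BG} as well as decoupling theory \cite{BD}. In their known forms, these estimates lose either a little integrability or a slowly growing factor. In this paper we remove the loss for the two model hypersurfaces of the theory.

For a smooth hypersurface $S\subset\R^n$ with surface measure $\omega$, let
$$\E f(x)=\int_S e^{ix\cdot\xi}f(\xi)\,d\omega(\xi)$$
be the extension operator. Compact pieces of hypersurface $S_1,\dots,S_n$ are \textit{transversal} if, for every choice of points $\xi_j\in S_j$, the corresponding normals are linearly independent. Bennett, Carbery and Tao \cite{BCT} conjectured that transversality implies
\begin{equation}\label{eq:conj}
\Big\|\prod_{j=1}^n\E f_j\Big\|_{L^{\frac2{n-1}}(\R^n)}\leq C\prod_{j=1}^n\|f_j\|_{L^2(S_j)}\quad\text{for }f_j\in L^2(S_j).
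\end{equation}

When $n=2$ this is a consequence of Plancherel's theorem, and for hyperplanes it is the Loomis--Whitney inequality. For $n\geq3$, it was shown in \cite{BCT} that \eqref{eq:conj} holds on balls of radius $R$ with constant $C_\e R^\e$. Guth \cite{Guth} proved the endpoint case of the associated Kakeya inequality, and this reduces the loss to a power of $\log R$, see \cite{Bennett,Zhang}. Tao \cite{Tao} obtained global estimates for all exponents strictly larger than $\frac2{n-1}$; for curved hypersurfaces see also \cite{BG}. One proposed route to the endpoint went through the Mizohata--Takeuchi conjecture, which Cairo \cite{Cairo} has disproved. As far as we know, \eqref{eq:conj} has remained open even for the sphere and the paraboloid in $\R^3$.

Our main result settles these cases in every dimension.

\begin{bigthm}\label{thm:main}
Let $n\geq3$. Let $S$ be either the unit sphere $\mathbb S^{n-1}$ or a paraboloid
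$$\{(-\tfrac12Q\xi\cdot\xi,\ \xi):\xi\in\R^{n-1}\},$$
where $Q$ is an invertible real symmetric matrix of any signature. If $S_1,\dots,S_n\subset S$ are compact and transversal, then \eqref{eq:conj} holds, with $C$ depending only on $S,S_1,\dots,S_n$.
\end{bigthm}

The exponent $\frac2{n-1}$ cannot be lowered, see Remark \ref{rmk:opt}. We deduce Theorem \ref{thm:main} from two estimates in which the product is replaced by a determinant. These need no transversality assumption.

\begin{bigthm}\label{thm:sphere}
Let $n\geq3$. For all $f_1,\dots,f_n\in L^2(\mathbb S^{n-1})$, the map $u=(\E f_1,\dots,\E f_n)$ satisfies
$$\|\det\D u\|_{L^{\frac2{n-1}}(\R^n)}\leq C(n)\prod_{j=1}^n\|f_j\|_{L^2(\mathbb S^{n-1})}.$$
\end{bigthm}

For paraboloids we write $n=d+1$, and the constant is explicit.

\begin{bigthm}\label{thm:parab}
Let $d\geq1$, let $Q$ be an invertible real symmetric $d\times d$ matrix, and let $u$ solve
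\begin{equation}\label{eq:schr}
i\p_tu+\tfrac12\sum_{a,b=1}^dQ_{ab}\p_a\p_bu=0
\end{equation}
with initial datum $u_0\in H^1(\R^d,\C^{d+1})$. Then
$$\int_{\R}\int_{\R^d}|\det(u,\p_1u,\dots,\p_du)|^{\frac2d}\,dx\,dt\leq\frac{\|u_0\|_{L^2}^{1+\frac2d}\,\|Q\D u_0\|_{L^2}}{\sqrt d\,|\det Q|^{2/d}}.$$
\end{bigthm}

For $d=1$, Theorem \ref{thm:parab} belongs to the circle of bilinear estimates of Ozawa--Tsutsumi \cite{OT} and Planchon--Vega \cite{PV}.

\subsection{Nonlinear elliptic estimates with a fourth order defect}

Serre \cite{Serre} discovered that positive semi-definite matrix fields $A$ with controlled divergence satisfy $(\det A)^{1/(n-1)}\in L^1$. Guerra, Rai\c t\u a and Schrecker \cite{GRS} developed his Monge--Amp\`ere argument into a general duality method. One pairs a cone-valued field with the Hessian of a solution of a $k$-Hessian equation, bounds the pairing from below pointwise, and bounds its integral from above using $\Div A$ or $\Div^2A$. Inequalities for fields with controlled divergence are closely related to multilinear Kakeya bounds, see for instance \cite{DP}.

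To apply this method to a solution of $\Delta u+u=0$, it is natural to take $A_{ab}=\re\sum_j\p_au_j\overline{\p_bu_j}$. This field is positive semi-definite, but
$$\Div^2A=\tfrac14\Delta^2|u|^2.$$
The right-hand side is in general not integrable, so the known estimates do not give a global bound. The next theorem shows that a defect of this form is nonetheless harmless. We write $\T^n_L=\R^n/L\Z^n$ and $A[\nu]=A\nu\cdot\nu$.

\begin{bigthm}\label{thm:elliptic}
For $n\geq3$ there are $\delta,C>0$, depending only on $n$, with the following property. Let $A$ be a smooth field of positive definite symmetric matrices on $\T^n_L$ and let $\tau=\tr A$. Suppose that
\begin{equation}\label{eq:defect}
\Div^2A=\tfrac14\Delta^2\tau+\Delta\di Z+g
\end{equation}
for a smooth vector field $Z$ and a smooth function $g$, and that for all unit vectors $\nu$
\begin{equation}\label{eq:structure}
|\p_\nu\tau|^2\leq4(1+\delta)\,\tau A[\nu],\qquad|Z\cdot\nu|^2\leq\delta\,\tau\min\{A[\nu],\,\tau-A[\nu]\}.
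\end{equation}
Then
$$\int_{\T^n_L}(\det A)^{\frac1{n-1}}\,dx\leq C\Big(\frac1{L^n}\int_{\T^n_L}\tau\,dx\Big)^{\frac1{n-1}}\int_{\T^n_L}\big(\tau+L^2|g|\big)\,dx.$$
\end{bigthm}

\subsection{Ideas of proof and open problems}

In \cite{Serre,GRS} the right-hand side of the auxiliary equation is a power of the quantity being estimated. With that choice we have no information on the fourth derivatives of the test function. We use instead the density which appears in the defect. There are three ingredients.
\begin{enumerate}
\item \textit{Duality modulo a null Lagrangian.} For Theorem \ref{thm:elliptic} we solve $\sigma_{n-1}(H)=\tr A$, where $H$ is a Hessian. Then $H$ need not be positive, and $A$ need not lie in the dual G\r{a}rding cone required in \cite{GRS}. We show that $\langle A,H\rangle-\det H$ still controls $(\det A)^{1/(n-1)}$, and the integral of $\det H$ is known exactly.
\item \textit{Concavity of the equation.} Differentiating the equation twice turns the fourth order term into a quadratic form in third derivatives. The part of this form with the wrong sign is absorbed using the first inequality in \eqref{eq:structure}, with the factor $\frac{n-2}{n-1}<1$.
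\item \textit{Slicing.} For Theorem \ref{thm:parab} we solve $\det H=|u|^2$ at each fixed time. The quadratic form is then an exact sum of squares, whatever the signature of $Q$.
\end{enumerate}

Several of these steps have antecedents. Testing a stress tensor with a convex weight is Morawetz's multiplier method. When $d=1$ the weight in (c) depends linearly on $|u|^2$, and one recovers the interaction functionals of \cite{CGT,PV}. Lemma \ref{lem:transport} is an Eulerian form of the semiconcavity of the squared Wasserstein distance \cite[Chapter 7]{AGS}. Integrating the twice differentiated Monge--Amp\`ere equation is a known device in optimal transport, see Kolesnikov \cite{Kol}. We have not seen the inequalities of Lemmas \ref{lem:dual} and \ref{lem:third} elsewhere.

Our argument uses the differential equation satisfied by $\E f$, and it does not prove \eqref{eq:conj} for general hypersurfaces. The following seems the natural next step.

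\begin{op}
Does \eqref{eq:conj} hold for all positively curved hypersurfaces, and for the light cone?
\end{op}

\subsection{Outline}

Section \ref{sec:notation} fixes notation. Section \ref{sec:cones} contains the algebraic inequalities and the facts we need about Hessian equations. In Section \ref{sec:schr} we prove Theorem \ref{thm:parab}, where the method takes its simplest form. Theorems \ref{thm:elliptic} and \ref{thm:sphere} are proved in Section \ref{sec:helm}, and Theorem \ref{thm:main} in Section \ref{sec:products}.

\section{Notation}\label{sec:notation}

For real matrices we set $\langle A,B\rangle=\tr(AB^\top)$ and $|A|^2=\langle A,A\rangle$. On $\C^N$ we use the product $(z,z')=\sum_jz_j\overline{z_j'}$. Spatial derivatives are denoted by $\D$ and $\p_a$, and derivatives with respect to a matrix variable by $\nabla$. The operator $\Div$ acts on rows and $\Div^2=\di\Div$. Unless indicated otherwise, $c$ and $C$ are positive constants depending only on the dimension.

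For positive semi-definite $d\times d$ matrices, with $A,B$ real symmetric and $G$ Hermitian, we have
\begin{equation}\label{eq:matrix}
\langle A,B\rangle\geq d(\det A\det B)^{1/d},\qquad\det\re G\geq\det G.
\end{equation}
The second inequality follows from the concavity of $\det^{1/d}$, as $\re G=\frac12(G+\overline G)$.

\section{The cone $\Gamma_{n-1}$ and Hessian equations}\label{sec:cones}

Let $\sigma_k(H)$ be the $k$-th elementary symmetric polynomial in the eigenvalues of a real symmetric $n\times n$ matrix $H$. We work with the \textit{open} G\r{a}rding cones
$$\Gamma_k=\{H:\sigma_1(H)>0,\dots,\sigma_k(H)>0\}.$$
We use the following classical facts \cite{Garding,CNS,Wang}. The cone $\Gamma_k$ is stable under addition of positive semi-definite matrices, and its elements have at least $k$ positive eigenvalues. On $\Gamma_k$ the function $\sigma_k^{1/k}$ is concave and $\nabla\sigma_k$ is positive definite. Finally, $\sigma_k$ is a null Lagrangian: if $w\in C^\infty(\T^n_L)$ and $H=\lambda I+\D^2w$, then
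\begin{equation}\label{eq:null}
\Div\nabla\sigma_k(H)=0,\qquad\int_{\T^n_L}\sigma_k(H)\,dx=\binom nk\lambda^kL^n.
\end{equation}

\subsection{Two algebraic inequalities}\label{sec:algebra}

Let $n\geq3$ and $H\in\Gamma_{n-1}$. We set
\begin{equation}\label{eq:defs}
F=\sigma_{n-1}(H),\quad N=\nabla\sigma_{n-1}(H),\quad q=\frac{\det H}F,\quad K=H-qI,\quad\theta=\frac{n-2}{n-1}.
\end{equation}
Choose an orthonormal basis in which $H$ is diagonal, with entries $h_1\geq\dots\geq h_n$. Then $N$ and $K$ are diagonal too, with entries $N_a$ and $K_a$. Since $h_{n-1}>0$, we may define
$$\Pi=\prod_{a<n}h_a,\qquad y_a=\frac1{h_a}\quad(a<n),\qquad Y=\sum_{a<n}y_a.$$
In these terms,
\begin{equation}\label{eq:formulas}
F=\Pi(1+h_nY),\qquad N_n=\Pi Y,\qquad h_aN_a=\Pi\big(1+h_n(Y-y_a)\big)\quad(a<n).
\end{equation}
In particular $0<1+h_nY\leq n$, so that $F\leq n\Pi$.

The first lemma takes the place of the duality pairing in \cite{GRS}.

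\begin{lemma}[Corrected duality pairing]\label{lem:dual}
The matrix $K$ is positive semi-definite, and
\begin{equation}\label{eq:KN}
K_aN_a\geq\frac F{2n},\qquad K_aN_n\geq\frac F{2n}\qquad\text{for }a<n.
\end{equation}
If $A$ is positive semi-definite and $\tr A=F$, then
\begin{equation}\label{eq:pairing}
\langle A,H\rangle-\det H=\langle A,K\rangle\geq c\,(\det A)^{\frac1{n-1}}.
\end{equation}
\end{lemma}

\begin{proof}
We have $q=h_n/(1+h_nY)$, so $K_n=h_n^2Y/(1+h_nY)\geq0$. Let $a<n$. We claim that
$$K_a\geq h_a/2,\qquad h_aN_a\geq F/n.$$
If $h_n\leq0$, then $q\leq0$, and \eqref{eq:formulas} gives $h_aN_a\geq F$. If $h_n>0$, then $1/q=1/h_n+Y\geq2/h_a$ and $h_aN_a\geq\Pi\geq F/n$. This proves the claim. Since also $h_aN_n\geq\Pi\geq F/n$, we obtain \eqref{eq:KN}.

The identity in \eqref{eq:pairing} holds because $q\tr A=\det H$. Moreover,
$$\prod_{a<n}K_a\geq2^{1-n}\Pi\geq cF\geq cA_{nn}.$$
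By the arithmetic-geometric mean inequality and Hadamard's inequality,
$$\langle A,K\rangle\geq\sum_{a<n}A_{aa}K_a\geq c\Big(\prod_{a=1}^nA_{aa}\Big)^{\frac1{n-1}}\geq c\,(\det A)^{\frac1{n-1}}.$$
\end{proof}

The second lemma will be applied to the third derivatives of the test function.

\begin{lemma}[Third order inequality]\label{lem:third}
Let $(t_{abc})$ be a fully symmetric real tensor and let $X_a$ be the matrix $(t_{abc})_{b,c}$. Set $\gamma_a=\langle N,X_a\rangle$ and $\cN=\sum_aN_a|X_a|^2$. Then
$$\sum_{a=1}^nh_a\,\nabla^2\sigma_{n-1}(H)(X_a,X_a)\leq\theta\Big(\frac1F\sum_{a=1}^nK_a\gamma_a^2+\cN\Big).$$
\end{lemma}

\begin{proof}
Write $B(X)=\nabla^2\sigma_{n-1}(H)(X,X)$. The concavity of $\sigma_{n-1}^{1/(n-1)}$ gives
\begin{equation}\label{eq:concave}
B(X_a)\leq\theta\,\gamma_a^2/F.
\end{equation}

\textit{Case 1: $h_n\geq0$.} We multiply \eqref{eq:concave} by $h_a=K_a+q$ and sum over $a$. It remains to check that $q\sum_a\gamma_a^2\leq F\cN$. By the Cauchy--Schwarz inequality and the symmetry of the tensor,
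$$\sum_a\gamma_a^2=\sum_a\Big(\sum_bN_bt_{abb}\Big)^2\leq\tr N\sum_{a,b}N_bt_{abb}^2\leq(\tr N)\,\cN.$$
Now $\tr N=2\sigma_{n-2}(H)$, and expanding the square shows that $\sigma_{n-1}^2\geq2\sigma_n\sigma_{n-2}$. Thus $q\tr N\leq F$, as required.

\textit{Case 2: $h_n<0$.} Here $q<0$, so \eqref{eq:concave} gives $h_aB(X_a)\leq\theta K_a\gamma_a^2/F$ for $a<n$. It therefore suffices to prove that
\begin{equation}\label{eq:negative}
|h_n|\,|B(X)|\leq\theta N_n|X|^2\quad\text{for every symmetric matrix }X.
\end{equation}
Since $\sigma_{n-1}$ is a sum of principal minors,
$$B(X)=\sum_{b\neq c}s_{bc}\big(X_{bb}X_{cc}-X_{bc}^2\big),$$
where $s_{bc}=s_{cb}$ is $\sigma_{n-3}$ of the eigenvalues other than $h_b,h_c$. Explicitly, for distinct $b,c<n$,
$$s_{bc}=\Pi y_by_c\big(1+h_n(Y-y_b-y_c)\big),\qquad s_{bn}=\Pi y_b(Y-y_b).$$
Put $z_b=y_b/Y$, so that $\sum_{b<n}z_b=1$. As $|h_n|Y<1$ and $N_n=\Pi Y$, we have
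$$0\leq|h_n|s_{bc}\leq N_nz_bz_c,\qquad0\leq|h_n|s_{bn}\leq N_nz_b(1-z_b).$$
Consider the matrix with off-diagonal entries $|h_n|s_{bc}$, $1\leq b,c\leq n$, and zero diagonal. For $b<n$, its $b$-th row sum is at most $2z_b(1-z_b)N_n\leq\frac12N_n\leq\theta N_n$. Its last row sum is at most $(1-\sum_bz_b^2)N_n\leq\theta N_n$. Each entry is then at most $\theta N_n$ as well, and \eqref{eq:negative} follows from $2|X_{bb}X_{cc}|\leq X_{bb}^2+X_{cc}^2$.
\end{proof}

\subsection{Hessian equations on the torus}

We rely on the following existence theorem.

\begin{theorem}\label{thm:existence}
Let $1\leq k\leq n$, let $0<\rho\in C^\infty(\T^n_L)$, and define $\lambda>0$ by $\binom nk\lambda^kL^n=\int\rho$. There is a unique $w\in C^\infty(\T^n_L)$ with mean zero such that
$$\lambda I+\D^2w\in\Gamma_k,\qquad\sigma_k(\lambda I+\D^2w)=\rho.$$
\end{theorem}

See Li \cite{Li} for $k=n$ and \cite[Section 3.3 and Appendix A]{GRS} for general $k$. The statement is also a special case of the solvability of the complex Hessian equation on compact K\"ahler manifolds \cite{DK}: on a flat complex torus, uniqueness shows that data independent of $\im z$ give a solution independent of $\im z$.

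By \eqref{eq:null}, the linearized operator is elliptic and in divergence form. It is therefore invertible between H\"older spaces of functions with mean zero. By the implicit function theorem, if $\rho$ depends smoothly on a parameter and has constant integral, then so does $w$.

We also need an oscillation bound. The barrier in its proof is the one used by Trudinger--Wang \cite{TW}.

\begin{lemma}\label{lem:osc}
Let $n\geq3$, $\lambda>0$ and $w\in C^\infty(\T^n_L)$. If $\lambda I+\D^2w\in\Gamma_{n-1}$ everywhere, then $\max w-\min w\leq C\lambda L^2$.
\end{lemma}

\begin{proof}
We may assume that $\min w=w(0)=0$. Let $M=\max w$ and $r=\sqrt n\,L$. With $\theta$ as in \eqref{eq:defs}, we claim that
$$w(x)+\tfrac\lambda2|x|^2\leq\big(M+\tfrac\lambda2r^2\big)(|x|/r)^\theta\quad\text{for }|x|\leq r.$$
This holds at $x=0$ and for $|x|=r$. If it failed, the difference of the two sides would have a maximum in the punctured ball. At that point the Hessian of the right-hand side would belong to $\Gamma_{n-1}$. But its eigenvalues are proportional to $(1,\dots,1,\theta-1)$, on which $\sigma_{n-1}$ vanishes. This proves the claim.

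By periodicity, $w$ attains its maximum at a point with $|x|\leq r/2$. Hence $M\leq2^{-\theta}(M+\lambda r^2/2)$, and the lemma follows.
\end{proof}

\section{Estimates for the Schr\"odinger equation}\label{sec:schr}

In this section we prove Theorem \ref{thm:parab}. We first obtain a differential inequality for periodic solutions and then let the period tend to infinity. Integrals without a domain are over $\T^d_L$.

\subsection{The stress tensor}

Let $v\colon\R\times\T^d_L\to\C^N$ be a solution of \eqref{eq:schr} which is a trigonometric polynomial in $x$ and vanishes nowhere. Write $\mathcal D_a=\sum_bQ_{ab}\p_b$ and define
$$\rho=|v|^2,\qquad m_a=\im(\mathcal D_av,v),\qquad T_{ab}=\re(\mathcal D_av,\mathcal D_bv)-\tfrac14\mathcal D_a\mathcal D_b\rho.$$
These quantities satisfy the conservation laws
\begin{equation}\label{eq:cons}
\p_t\rho+\di m=0,\qquad\p_tm+\Div T=0.
\end{equation}
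Indeed, a pair of frequencies $\xi,\xi'$ contributes to $\rho$ a multiple of $e^{i(\xi-\xi')\cdot(x-tV)}$, where $V=\frac12Q(\xi+\xi')$. Its contributions to $m$ and $T$ are the same function multiplied by $V$ and $V\otimes V$, respectively. The quantities
$$M=\int\rho,\qquad E=\int|Q\D v|^2=\int\tr T$$
do not depend on $t$.

Let $G$ be the Gram matrix of the projections of $\mathcal D_1v,\dots,\mathcal D_dv$ onto the complex orthogonal complement of $v$:
$$G_{ab}=(\mathcal D_av,\mathcal D_bv)-\rho^{-1}(\mathcal D_av,v)\overline{(\mathcal D_bv,v)}.$$
It is positive semi-definite, and $\mathcal G=\rho\det G$ is the Gram determinant of $v,\mathcal D_1v,\dots,\mathcal D_dv$. Since $(\mathcal D_av,v)=\frac12\mathcal D_a\rho+im_a$, we obtain the vector-valued form of Madelung's decomposition,
\begin{equation}\label{eq:madelung}
T=\frac{m\otimes m}\rho+\re G-\frac\rho4\,Q(\D^2\log\rho)Q.
\end{equation}

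\subsection{Duality with the Monge--Amp\`ere equation}

Let $\lambda=M^{1/d}/L$. By Theorem \ref{thm:existence} and the comments following it, there is a smooth function $w$ on $\R\times\T^d_L$ such that
$$H=\lambda I+\D^2w\ \text{ is positive definite},\qquad\det H=\rho.$$
By \eqref{eq:null}, the field $\rho H^{-1}$ is divergence free. The next two lemmas deal with the first and the last term in \eqref{eq:madelung}.

\begin{lemma}\label{lem:transport}
At every time, $\int\big(\rho^{-1}Hm\cdot m+m\cdot\D\p_tw\big)\geq0$.
\end{lemma}

\begin{proof}
Let $\zeta=\D\p_tw$. Differentiating $\det H=\rho$ in time gives $\p_t\rho=\di(\rho H^{-1}\zeta)$. By \eqref{eq:cons}, the vector field $m+\rho H^{-1}\zeta$ is divergence free, so
$$\int\big(m\cdot\zeta+\rho H^{-1}\zeta\cdot\zeta\big)=0.$$
Adding this to the integral in the statement, we obtain $\int\rho^{-1}|H^{1/2}(m+\rho H^{-1}\zeta)|^2$.
\end{proof}

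\begin{lemma}[Sign of the dispersive term]\label{lem:bohm}
At every time, $\int\rho\,\langle Q(\D^2\log\rho)Q,H\rangle\leq0$.
\end{lemma}

\begin{proof}
Let $H^{ij}$ be the entries of $H^{-1}$. We differentiate $\log\det H=\log\rho$ twice and use $\p_a\p_bH_{ij}=\p_i\p_jH_{ab}$ to find
$$\p_a\p_b\log\rho=\sum_{i,j}H^{ij}\p_i\p_jH_{ab}-\tr(H^{-1}\p_aH\,H^{-1}\p_bH).$$
Multiply by $-\rho\,(QHQ)_{ab}$, sum, and integrate the first term by parts. Since $\rho H^{-1}$ is divergence free, the integral in the statement equals $-\int\rho\,\mathcal B$, where
$$\mathcal B=\sum_{i,j}H^{ij}\tr(Q\,\p_iH\,Q\,\p_jH)+\sum_{a,b}(QHQ)_{ab}\tr(H^{-1}\p_aH\,H^{-1}\p_bH).$$
Fix a point. Let $(o_a)$ be an orthonormal basis of eigenvectors of $H^{1/2}QH^{1/2}$, with eigenvalues $\mu_a$, and put $e_a=H^{-1/2}o_a$. Then
$$H^{-1}=\sum_ae_a\otimes e_a,\qquad Q=\sum_a\mu_a\,e_a\otimes e_a,\qquad QHQ=\sum_a\mu_a^2\,e_a\otimes e_a.$$
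In terms of the symmetric tensor $t_{abc}=\D^3w(e_a,e_b,e_c)$, we get
$$\mathcal B=\sum_{a,b,c}(\mu_a\mu_b+\mu_a^2)\,t_{abc}^2=\frac12\sum_{a,b,c}(\mu_a+\mu_b)^2\,t_{abc}^2\geq0.$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:parab}]
Let $v$ be as above. Using \eqref{eq:cons}, then \eqref{eq:madelung} with the two lemmas, and finally \eqref{eq:matrix}, we have
\begin{align*}
\frac d{dt}\int m\cdot\D w&=\int\big(\langle T,H\rangle+m\cdot\D\p_tw\big)-\lambda E\\
&\geq\int\langle\re G,H\rangle-\lambda E\ \geq\ d\int\mathcal G^{1/d}-\lambda E.
\end{align*}
The function $w$ is $L$-periodic in $x_a$ and $\p_a^2w\geq-\lambda$. Taylor's formula with increments $\pm L$ therefore gives $|\p_aw|\leq\lambda L/2=M^{1/d}/2$. Also $\int|m|\leq(ME)^{1/2}$. Integrating in time, we obtain for each $t_0>0$
\begin{equation}\label{eq:periodic}
d\int_{-t_0}^{t_0}\int_{\T^d_L}\mathcal G^{1/d}\,dx\,dt\leq\sqrt d\,M^{\frac12+\frac1d}E^{\frac12}+\frac{2t_0M^{1/d}E}L.
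\end{equation}

Suppose now that $\widehat{u_0}\in C_c^\infty$, and let $u^L(t,x)=\sum_{k\in\Z^d}u(t,x+Lk)$. This solves \eqref{eq:schr} and is a trigonometric polynomial in $x$. As $L\to\infty$, we have $u^L\to u$ in $C^1_{\rm loc}$. Moreover, the norms of $u^L(0)$ and $Q\D u^L(0)$ in $L^2(\T^d_L)$ converge to those of $u_0$ and $Q\D u_0$ in $L^2(\R^d)$.

We apply \eqref{eq:periodic} to $v=(u^L,\e)$, where $\e>0$ is constant. Appending a component can only increase a Gram determinant, so
$$\mathcal G\geq|\det Q|^2\,|\det(u^L,\p_1u^L,\dots,\p_du^L)|^2.$$
Let $\e\to0$, then $L\to\infty$, and then $t_0\to\infty$. Fatou's lemma gives the stated inequality. For general $u_0\in H^1$ we approximate the datum. The solutions converge in $C(\R,H^1)$, and we apply Fatou's lemma along a subsequence for which they converge almost everywhere together with their gradients.
\end{proof}

\section{Estimates for the Helmholtz equation}\label{sec:helm}

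For the sphere there is no distinguished time variable, and the $(n-1)$-Hessian equation replaces the Monge--Amp\`ere equation on slices. We first prove Theorem \ref{thm:elliptic}. We then verify its hypotheses for a regularized stress tensor.

\subsection{The elliptic estimate}

\begin{proof}[Proof of Theorem \ref{thm:elliptic}]
All integrals are over $\T^n_L$. Let $n\lambda^{n-1}L^n=\int\tau$. Theorem \ref{thm:existence} provides a smooth $w$ with mean zero such that
$$H=\lambda I+\D^2w\in\Gamma_{n-1},\qquad\sigma_{n-1}(H)=\tau.$$
We use the notation \eqref{eq:defs}, so that $F=\tau$, and we set $\cN=\sum_{i,j}N_{ij}\langle\p_iH,\p_jH\rangle\geq0$. By \eqref{eq:null} we have $\int\det H=\lambda^nL^n>0$. Hence \eqref{eq:pairing} and \eqref{eq:defect} give
\begin{equation}\label{eq:start}
\int\langle A,K\rangle\leq\int\langle A,H\rangle=\lambda\int\tau+\frac14\int\tau\Delta^2w-\int Z\cdot\D\Delta w+\int gw.
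\end{equation}

We begin with the fourth order term. Differentiating the equation, we find $\p_a\tau=\langle N,\p_aH\rangle$ and
$$\p_a\p_b\tau=\sum_{i,j}N_{ij}\p_i\p_jH_{ab}+\nabla^2\sigma_{n-1}(H)(\p_aH,\p_bH).$$
As $\Div N=0$, integration by parts yields
$$\int\tau\Delta^2w=\int\langle\D^2\tau,H\rangle=\int\Big(\sum_{a,b}H_{ab}\nabla^2\sigma_{n-1}(H)(\p_aH,\p_bH)-\cN\Big).$$
The last integrand is invariant under rotations. At each point we evaluate it in a basis which diagonalizes $H$, and we apply Lemma \ref{lem:third} to $\D^3w$. Since $K\geq0$, the first inequality in \eqref{eq:structure} gives
$$\frac1\tau\sum_aK_a(\p_a\tau)^2\leq4(1+\delta)\langle A,K\rangle.$$
Therefore
\begin{equation}\label{eq:fourth}
\frac14\int\tau\Delta^2w\leq\theta(1+\delta)\int\langle A,K\rangle-\frac{1-\theta}4\int\cN.
\end{equation}

For the term containing $Z$ we work in the same basis. By \eqref{eq:structure}, we have $Z_a^2\leq\delta\tau A_{aa}$ for $a<n$ and $Z_n^2\leq\delta\tau\sum_{a<n}A_{aa}$. Thus \eqref{eq:KN} gives
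$$\sum_{a=1}^n\frac{Z_a^2}{N_a}\leq4n\delta\,\langle A,K\rangle.$$
Moreover $\sum_aN_a(\p_a\Delta w)^2\leq n\cN$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:Z}
|Z\cdot\D\Delta w|\leq n\sqrt\delta\,\big(\langle A,K\rangle+\cN\big).
\end{equation}

Since $\theta<1$, we can fix $\delta=\delta(n)$ with $\delta+n\sqrt\delta\leq(1-\theta)/4$. We insert \eqref{eq:fourth} and \eqref{eq:Z} into \eqref{eq:start}, and we use the bound $|w|\leq C\lambda L^2$ from Lemma \ref{lem:osc}. This gives
$$\frac{1-\theta}2\int\langle A,K\rangle\leq\lambda\int\tau+C\lambda L^2\int|g|.$$
The theorem now follows from \eqref{eq:pairing}.
\end{proof}

\subsection{The stress tensor}

Let $u$ be as in Theorem \ref{thm:sphere}. By homogeneity we may assume that $\|f_j\|_{L^2}=1$ for all $j$. Then $u$ and all its derivatives are bounded, and $\Delta u+u=0$. Set
$$\rho_0=|u|^2,\qquad(A_0)_{ab}=\re(\p_au,\p_bu),\qquad\tau_0=\tr A_0.$$
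We have $\Delta\rho_0=2\tau_0-2\rho_0$ and $\Div A_0=\frac12\D\tau_0-\frac12\D\rho_0$. Hence
\begin{equation}\label{eq:identities}
\tau_0=\rho_0+\tfrac12\Delta\rho_0,\qquad\Div A_0=\tfrac14\D\Delta\rho_0.
\end{equation}
We will also use the Agmon--H\"ormander bound \cite{AH}
\begin{equation}\label{eq:AH}
\int_{B_R(y)}\rho_0\,dx\leq CR\quad\text{for all }y\in\R^n,\ R>0.
\end{equation}
It follows by splitting the sphere into finitely many graphs and applying Plancherel's theorem on hyperplanes.

To obtain \eqref{eq:structure} we average over a large fixed scale. Take a nonzero Schwartz function $\kappa\geq0$ whose Fourier transform is supported in $B_1$. Let $\eta$ be the multiple of $\kappa*(1+|\cdot|)^{-n-1}$ with integral one. Then $\eta$ is comparable to $(1+|x|)^{-n-1}$, and $\widehat\eta$ is supported in $B_1$. Consequently
\begin{equation}\label{eq:multiplier}
|b(-i\D)\eta|\leq C\|b\|_{C^{2n+2}(B_2)}\,\eta\quad\text{for }b\in C^\infty(\overline{B_2}).
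\end{equation}
Indeed, after multiplication by a cutoff equal to one on $B_1$, the symbol $b$ has a kernel which is $O((1+|y|)^{-2n-2})$, while $\eta(x-y)\leq C(1+|y|)^{n+1}\eta(x)$.

Let $\eta_\e(x)=\e^n\eta(\e x)$, and let $\rho_1,A_1,\tau_1$ be the convolutions of $\rho_0,A_0,\tau_0$ with $\eta_\e$. They again satisfy \eqref{eq:identities}, and $\rho_1>0$.

\begin{lemma}\label{lem:moll}
There is $\e_0(n)>0$ such that, for $0<\e\leq\e_0$ and all unit vectors $\nu$:
\begin{enumerate}
\item $|\D^k\rho_1|\leq C(n,k)\,\e^k\rho_1$ for all $k$, and $|\tau_1-\rho_1|\leq C\e^2\rho_1\leq\frac12\rho_1$;
\item $|\p_\nu\tau_1|\leq(2+C\e^2)(\tau_1A_1[\nu])^{1/2}$;
\item $|\p_\nu\Delta\rho_1|\leq C\e^2\big(\tau_1\min\{A_1[\nu],\tau_1-A_1[\nu]\}\big)^{1/2}$;
\item $A_0[\nu]\leq C(n,\e)A_1[\nu]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from \eqref{eq:multiplier} and \eqref{eq:identities}. Next, we have $|\p_\nu\rho_0|\leq2(\rho_0A_0[\nu])^{1/2}$. Convolving $\p_\nu\rho_0$ with $\eta_\e$ and with $\Delta\eta_\e$, and using the Cauchy--Schwarz inequality, we get
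$$|\p_\nu\rho_1|\leq2(\rho_1A_1[\nu])^{1/2},\qquad|\p_\nu\Delta\rho_1|\leq C\e^2(\rho_1A_1[\nu])^{1/2}.$$
Together with (a), this proves (b) and the first of the two bounds in (c).

For the second bound, choose orthonormal coordinates in which $\nu$ is the last basis vector, and put $\beta=\tau_0-A_0[\nu]$. By \eqref{eq:identities}, the last component of $\Div A_0$ gives
$$(1+\tfrac14\Delta)\p_n\rho_0=\p_n\beta-\sum_{b<n}\p_b(A_0)_{nb}.$$
For $\e\leq\frac12$ the function $\zeta=\Delta(1+\frac14\Delta)^{-1}\eta_\e$ is well defined, and $|\D\zeta|\leq C\e^3\eta_\e$ by \eqref{eq:multiplier}. Convolving the previous identity with $\zeta$, we find
$$\p_n\Delta\rho_1=\p_n\zeta*\beta-\sum_{b<n}\p_b\zeta*(A_0)_{nb}.$$
Since $A_0$ is positive semi-definite, both $\beta$ and $|(A_0)_{nb}|$, $b<n$, are at most $(\tau_0\beta)^{1/2}$. The Cauchy--Schwarz inequality now completes the proof of (c).

Finally, $\p_\nu u=\p_\nu u*\varphi$ for a fixed Schwartz function $\varphi$ whose Fourier transform equals one on the sphere. Hence $A_0[\nu]\leq C\,A_0[\nu]*|\varphi|$, and (d) follows since $|\varphi|\leq C(n,\e)\eta_\e$.
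\end{proof}

It remains to localize and periodize.

\begin{proof}[Proof of Theorem \ref{thm:sphere}]
Let $\e\leq\e_0$ be a small constant to be fixed below, and let $R\geq\e^{-2}$. The weight $\chi(x)=\exp(-\sqrt{1+|x|^2/R^2})$ satisfies $|\D^k\chi|\leq C(n,k)R^{-k}\chi$. Define
$$A_2=\chi\big(A_1+(\e R)^{-2}\tau_1I\big),\qquad\tau_2=\tr A_2,\qquad Z_2=-\tfrac18\D(\chi\Delta\rho_1)-\tfrac12\rho_1\D\chi.$$

\textit{Step 1: the pointwise conditions.} We have $\tau_2=(1+n(\e R)^{-2})\chi\tau_1$, where $(\e R)^{-2}\leq\e^2$. Both $A_2[\nu]$ and $\tau_2-A_2[\nu]$ are at least $(\e R)^{-2}\chi\tau_1$. Therefore
$$R^{-1}\chi\tau_1\leq\e\big(\tau_2\min\{A_2[\nu],\tau_2-A_2[\nu]\}\big)^{1/2}.$$
This controls the terms in $\p_\nu\tau_2$ and $Z_2$ in which a derivative falls on $\chi$. The remaining terms are controlled by Lemma \ref{lem:moll}(b) and (c). We obtain
\begin{align*}
|\p_\nu\tau_2|&\leq(2+C\e)(\tau_2A_2[\nu])^{1/2},\\
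|Z_2\cdot\nu|&\leq C\e\big(\tau_2\min\{A_2[\nu],\tau_2-A_2[\nu]\}\big)^{1/2}.
\end{align*}
We now fix $\e=\e(n)$ so that $A_2$ and $Z_2$ satisfy \eqref{eq:structure}.

\textit{Step 2: the differential condition.} Write $\phi\approx\psi$ if $|\phi-\psi|\leq CR^{-2}\chi\rho_1$. By Lemma \ref{lem:moll}(a), terms containing the factor $(\e R)^{-2}$ or at least two derivatives of $\chi$ are negligible in this sense. Leibniz's rule and \eqref{eq:identities} thus give
\begin{align*}
\Div^2A_2&\approx\tfrac14\chi\Delta^2\rho_1+\tfrac12\D\chi\cdot\D\Delta\rho_1,\\
\Delta^2(\chi\rho_1)&\approx\chi\Delta^2\rho_1+4\,\D\chi\cdot\D\Delta\rho_1,\\
\Delta\di(\rho_1\D\chi)&\approx\D\chi\cdot\D\Delta\rho_1,\\
\Delta^2\tau_2&\approx\Delta^2(\chi\rho_1)+\tfrac12\Delta^2(\chi\Delta\rho_1).
\end{align*}
Combining these relations, we see that
$$g_2=\Div^2A_2-\tfrac14\Delta^2\tau_2-\Delta\di Z_2\approx0.$$
Since \eqref{eq:AH} is uniform in $y$, it also holds for $\rho_1$. Summing over annuli gives $\int_{\R^n}\chi\rho_1\leq CR$, and so
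\begin{equation}\label{eq:mass}
\int_{\R^n}\big(\tau_2+R^2|g_2|\big)\,dx\leq CR.
\end{equation}

\textit{Step 3: periodization.} Let $A,Z,g$ be the sums of the translates of $A_2,Z_2,g_2$ by $R\Z^n$. These series converge with all their derivatives, and the sums satisfy \eqref{eq:defect} on $\T^n_R$. Each inequality in \eqref{eq:structure} is preserved under sums, by the Cauchy--Schwarz inequality. Theorem \ref{thm:elliptic} with $L=R$, together with \eqref{eq:mass}, yields
$$\int_{\T^n_R}(\det A)^{\frac1{n-1}}\,dx\leq C\,(R^{1-n})^{\frac1{n-1}}R=C.$$
On $[-\frac R2,\frac R2]^n$ we have $A\geq\chi A_1\geq cA_0$ by Lemma \ref{lem:moll}(d). Also $\det A_0\geq|\det\D u|^2$ by \eqref{eq:matrix}. Letting $R\to\infty$, we conclude that $\int_{\R^n}|\det\D u|^{2/(n-1)}\leq C$.
\end{proof}

\section{From determinants to products}\label{sec:products}

Transversality says that the symbols of the determinants in Theorems \ref{thm:sphere} and \ref{thm:parab} do not vanish. We can therefore divide by them, using the standard separation of variables by Fourier series.

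\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $p=\frac2{n-1}\leq1$ and $u=(\E f_1,\dots,\E f_n)$. For the sphere, set $W(f_1,\dots,f_n)=\det\D u$. For a paraboloid, $u$ solves \eqref{eq:schr} with the first coordinate as time, and we set $W(f_1,\dots,f_n)=\det(u,\p_1u,\dots,\p_{n-1}u)$. In both cases
\begin{equation}\label{eq:W}
\|W(f_1,\dots,f_n)\|_{L^p(\R^n)}\leq C\prod_j\|f_j\|_{L^2(S_j)},
\end{equation}
where constants may now depend on $S,S_1,\dots,S_n$. For the sphere this is Theorem \ref{thm:sphere}. For a paraboloid we normalize $\|f_j\|_{L^2}=1$. Then $\|u(0)\|_{H^1}\leq C$ because the $S_j$ are compact, and Theorem \ref{thm:parab} applies.

By multilinearity,
$$W(f_1,\dots,f_n)(x)=\int_{S_1\times\dots\times S_n}e^{ix\cdot(\zeta_1+\dots+\zeta_n)}P(\zeta_1,\dots,\zeta_n)\prod_jf_j(\zeta_j)\,d\omega(\zeta_j)$$
for a polynomial $P$. For the sphere, $P=i^n\det(\zeta_1,\dots,\zeta_n)$. For a paraboloid, with $\zeta_j=(-\frac12Q\xi_j\cdot\xi_j,\xi_j)$, it is $i^{n-1}$ times the determinant of the vectors $(1,\xi_j)$. The normals are $\zeta_j$ and $(1,Q\xi_j)$, respectively, so $P$ does not vanish on $S_1\times\dots\times S_n$.

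Choose a smooth compactly supported function on $(\R^n)^n$ which equals $1/P$ on this set, and expand it in a Fourier series on a large cube. This gives
$$\frac1P=\sum_{k\in\Z^{n^2}}c_k\prod_{j=1}^ne^{iy_{k,j}\cdot\zeta_j}\quad\text{on }S_1\times\dots\times S_n,$$
with $y_{k,j}\in\R^n$ and rapidly decreasing coefficients $c_k$. Put $f_{k,j}(\zeta)=e^{iy_{k,j}\cdot\zeta}f_j(\zeta)$. Then, pointwise,
$$\prod_j\E f_j=\sum_kc_k\,W(f_{k,1},\dots,f_{k,n}).$$
Since $p\leq1$ and $\|f_{k,j}\|_{L^2}=\|f_j\|_{L^2}$, estimate \eqref{eq:W} gives
$$\Big\|\prod_j\E f_j\Big\|_{L^p}^p\leq C\sum_k|c_k|^p\prod_j\|f_j\|_{L^2}^p.$$
The series converges, and \eqref{eq:conj} follows.
\end{proof}

\begin{remark}[Optimality]\label{rmk:opt}
We recall the usual example. Suppose that each $S_j$ has nonempty interior in $S$, and let $f_j$ be the characteristic function of a cap of radius $1/R$ in $S_j$. Then $\|f_j\|_{L^2}\leq CR^{(1-n)/2}$, while $|\E f_j|\geq cR^{1-n}$ on $B_{cR}(0)$. An estimate of the form \eqref{eq:conj} in $L^p$ thus forces $R^{n/p}\leq CR^{n(n-1)/2}$ for large $R$, that is, $p\geq\frac2{n-1}$.
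\end{remark}

\end{document}
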